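\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\IL}{\mathsf{L}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{R}}
\newcommand{\grad}{\mathrm{grad}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title[Sharp and nonlinear Calder\'on-Zygmund inequalities]{Sharp and nonlinear Calder\'on-Zygmund inequalities on Riemannian and K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p\leq 2$. We show that on every compact K\"ahler manifold the scalar curvature $S$ controls the full curvature tensor:
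$$
\|\Rm\|_{\IL^p}\leq (p-1)^{-2}\|S\|_{\IL^p}+4(p-1)^{-1}\Theta ,
$$
where $\Theta$ is an explicit cohomological quantity. Nothing is assumed about the K\"ahler metric, and the range of $p$ is exact. An endpoint version bounds the curvature tensor in weak $\IL^1$ under a lower Ricci bound, without a noncollapsing assumption. Both follow from a Calder\'on-Zygmund inequality for Hermitian metrics on holomorphic bundles. We also find the best constant in the $\IL^p$-Calder\'on-Zygmund inequality on complete manifolds of dimension at least three with Ricci curvature bounded below, and prove that maps into Cartan-Hadamard manifolds satisfy the inequality with the same constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete Riemannian $m$-manifold and let $1<p<\infty$. G\"uneysu and Pigola \cite{GP} asked which geometries support the \emph{Calder\'on-Zygmund inequality}
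$$
(\mathrm{CZ}(p))\qquad \|\Hess(u)\|_p\leq C_1\|u\|_p+C_2\|\Delta u\|_p,\qquad u\in\C^\infty_{\mathrm c}(M),
$$
and how the geometry enters the constants. The inequality says that a second order tensor is controlled by its trace. Read in this way, it leads to three problems:
\begin{itemize}
\item \emph{Problem 1: What is the best constant $C_2$ under a lower Ricci bound?}
\item \emph{Problem 2: Does the tension field of a map control its Hessian, with no bound on the differential of the map?}
\item \emph{Problem 3: Do the traces of the curvature tensor control the whole tensor, with no a priori bound on the metric?}
\end{itemize}

For $p=2$ there are classical answers, given by the integral formulas of Bochner, of Eells and Sampson \cite{ES} and, for K\"ahler metrics, of Calabi \cite{Ca}. For $p\neq2$ the situation is as follows.

\begin{itemize}
\item[(A)] A lower Ricci bound implies $\mathrm{CZ}(p)$ for $1<p<2$, by the heat kernel estimates of Cao, Cheng and Thalmaier \cite{CCT}. It does not do so for any $p>2$ \cite{HMRV}. In the latter range it suffices to add a positive injectivity radius \cite{GP,MMPV} or a bound on the curvature tensor \cite{HW}. These methods do not give best constants.
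\item[(B)] An inequality for maps is proved in \cite{GP2}. It involves a Lipschitz constant of the map and the harmonic radii of both manifolds.
\item[(C)] A two-sided Ricci bound and a lower volume bound give local integral bounds on the curvature tensor up to $\IL^2$ \cite{CN,JN}. What survives under a lower Ricci bound is the subject of problems of Yau and Naber; see \cite{Na}, and \cite{JL} for an $\IL^1$-bound on the Ricci tensor of K\"ahler manifolds.
\end{itemize}

We show that all three $\IL^2$-estimates extend to $1<p\leq2$ with universal constants. For an integer $d\geq2$ put
$$
A(d,p):=\Big(\frac1\ell+\frac{1-1/\ell}{(p-1)^2}\Big)^{1/2},\qquad \ell:=\max(d,3),
$$
so that $1\leq A(d,p)\leq 1/(p-1)$. The first result concerns Problems 1 and 2.

\begin{Theorem}\label{maps}
Let $M$ be complete with $m\geq2$ and $\Ric\geq-K$, $K\geq0$. Let $N$ be a Cartan-Hadamard manifold, $o\in N$, and let $u:M\to N$ be smooth and equal to $o$ outside a compact set. Then for $1<p\leq2$,
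\begin{equation}\label{czmaps}
\|\Hess(u)\|_p\leq \frac{2K}{p-1}\|\Id(u,o)\|_p+A(m,p)\|\tau(u)\|_p ,
\end{equation}
where $\tau(u)$ is the tension field. If $K=0$, one also has
$$
\lambda\,\mathrm{vol}\{|\Hess(u)|>\lambda\}\leq2\|\tau(u)\|_1\qquad\text{for all }\lambda>0.
$$
\end{Theorem}

For $N=\IR$ this is $\mathrm{CZ}(p)$. If $m\geq3$, then \emph{no Riemannian $m$-manifold satisfies $\mathrm{CZ}(p)$ with $C_2<A(m,p)$} (Proposition \ref{best}). In particular $A(m,p)$ is the best constant in the classical inequality on $\IR^m$.

Next, let $(X,\omega)$ be a compact K\"ahler manifold of complex dimension $n\geq2$. All norms on $X$ refer to the \emph{normalized} volume measure $\nu$. For a holomorphic vector bundle $E\to X$ set
$$
T(E):=4\pi^2n(n-1)\,\frac{(2c_2(E)-c_1(E)^2)\cdot[\omega]^{n-2}}{[\omega]^n},\qquad T_+(E):=\max(T(E),0).
$$

\begin{Theorem}\label{bundles}
For every Hermitian metric $h$ on $E$, all $1<p\leq2$ and all $\lambda>0$, the Chern curvature $F_h$ satisfies
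\begin{align*}
\|F_h\|_p&\leq A(n,p)\|i\Lambda F_h\|_p+2\sqrt{T_+(E)},\\
\lambda\,\nu\{|F_h|>\lambda\}&\leq 2\|i\Lambda F_h\|_1+2\sqrt{T_+(E)}.
\end{align*}
\end{Theorem}

The constants see $\omega$ only through its class. We may therefore take for $h$ the K\"ahler metric itself, and this gives our main result. Write
$$
\Theta:=\max\big(T_+(\mathrm T^{1,0}X),\,T_+(\det \mathrm T^{1,0}X)\big)^{1/2}.
$$

\begin{Theorem}\label{main}
On every compact K\"ahler manifold of dimension $n\geq2$, the curvature tensor $\Rm$, the Ricci tensor and the scalar curvature $S$ satisfy, for all $1<p\leq2$ and $\lambda>0$,
\begin{align}
\|\Rm\|_p\leq\frac{\|\Ric\|_p}{p-1}+2\Theta&\leq\frac{\|S\|_p}{(p-1)^2}+\frac{4\Theta}{p-1},\label{curv}\\
\lambda\,\nu\{|\Rm|>\lambda\}&\leq2\|\Ric\|_1+2\Theta.\label{curvweak}
\end{align}
\end{Theorem}

We know of no earlier estimate of this kind for $p<2$. An estimate like (\ref{curv}) fails for $p=1$ and for every $p>2$, whatever the constants (Proposition \ref{range}). Since the mean value $\overline S=2\pi n\,c_1(X)\cdot[\omega]^{n-1}/[\omega]^n$ of $S$ is cohomological as well, (\ref{curvweak}) yields an a priori bound.

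\begin{Corollary}\label{lower}
If in addition $\Ric\geq-K$ with $K\geq0$, then
$$
\sup_{\lambda>0}\lambda\,\nu\{|\Rm|>\lambda\}\leq 2\overline S+4nK+2\Theta .
$$
In particular, for K\"ahler metrics in $2\pi c_1(X)$ with $\Ric\geq0$ on a Fano manifold, the left-hand side is bounded in terms of $n$ alone.
\end{Corollary}

In the proofs, the Calder\'on-Zygmund decomposition is replaced by an obstacle problem. This idea is due to Ouyang, Spector and Stockdale \cite{OSS}, and Chen, Jiang, Li and Li \cite{CJLL} used it for the Riesz transform on manifolds. We pass from a single level to $\IL^p$ by means of Burkholder's function \cite{Bu} and its integral representation \cite{BM}. In the flat plane, the one-level inequality (\ref{onelevel}) below follows from the recent quasiconvexity theorem of Agazzi et al.\ \cite{Ag}, whose method extends to the Beurling-Ahlfors transform on forms; see also Guerra \cite{Gu} for planar Hessians. We claim no novelty for this linear mechanism.

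Our contribution is to carry it over to nonlinear operators. Given a map or a metric and a level $\lambda$, we modify it on a set of controlled volume so that its tension field or mean curvature is essentially bounded by $\lambda$. We then apply the $\IL^2$-formula to the modified object. The volume is controlled because the target, or the space of Hermitian forms, has nonpositive curvature. For bundles, our equation is a variant of the perturbed equation of Uhlenbeck and Yau \cite{UY}.

We do not determine the best constant for $m=2$, nor on $\IR^m$ for $p>2$, and we do not claim that the constants in (\ref{curv}) are optimal. Corollary \ref{lower} is a global weak type bound. It settles neither the local nor the strong $\IL^1$-problem.

Section \ref{setting} fixes the notation, and Section \ref{obst} treats the obstacle problem. Theorem \ref{maps} is proved in Section \ref{secmaps} and the K\"ahler results in Section \ref{seckaehler}. Section \ref{secopt} deals with optimality. An elementary inequality is deferred to the appendix.

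\section{Setting and notation}\label{setting}

Manifolds are smooth, connected and without boundary. We write $\Id(\bullet,\bullet)$ for the distance and $\mu$ for the volume measure. As in \cite{GP}, the operator $\Delta=-\tr\Hess$ is \emph{nonnegative}. For a map $v:M\to N$ we put $\Hess(v):=\nabla\Id v$ and $\tau(v):=\tr\Hess(v)$. Tensors carry their Hilbert-Schmidt norms, so $|\tau(v)|^2\leq m|\Hess(v)|^2$. For a smooth function $\varphi$ on the target one has
\begin{equation}\label{chain}
-\Delta(\varphi\circ v)=\tr\Hess(\varphi)(\Id v,\Id v)+\Id\varphi(\tau(v)).
\end{equation}
If $s$ is a $\W^{2,q}_{\mathrm{loc}}$-section of a vector bundle, two applications of \cite[Lemma 7.7]{GT} give
\begin{equation}\label{local}
\nabla s=0\quad\text{and}\quad\nabla^2s=0\qquad\text{a.e. on }\{s=0\}.
\end{equation}

At a point of a K\"ahler manifold choose coordinates with $\omega=i\sum\Id z^j\wedge\Id\bar z^j$, and write $F_h=\sum F_{j\bar k}\,\Id z^j\wedge\Id\bar z^k$. We set
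$$
\Phi_h:=i\Lambda F_h=\sum_jF_{j\bar j},\qquad |F_h|^2:=\sum_{j,k}|F_{j\bar k}|_h^2 .
$$
Thus $\Phi_h$ is $h$-self-adjoint and $|\Phi_h|^2\leq n|F_h|^2$. On functions, $i\Lambda\bar\partial\partial=\Delta/2$. The identity
$$
n(n-1)\tr(iF_h\wedge iF_h)\wedge\omega^{n-2}=(|\Phi_h|^2-|F_h|^2)\,\omega^n
$$
and Chern-Weil theory give (cf. \cite[Chapter IV]{Ko})
\begin{equation}\label{CW}
\int_X\big(|F_h|^2-|\Phi_h|^2\big)\Id\nu=T(E).
\end{equation}
By approximation, (\ref{CW}) holds for metrics $h$ of class $\W^{2,q}$, $q>2n$. In a unitary frame our conventions are $|\Rm|^2=\sum|\Rm_{i\bar jk\bar l}|^2$, $|\Ric|^2=\sum|\Ric_{j\bar k}|^2$ and $S=\sum\Ric_{j\bar j}$.

\section{A nonlinear obstacle problem and its consequences}\label{obst}

Let $V\to M$ be a Euclidean vector bundle with a metric connection. We consider operators on sections of $V$ of the form
\begin{equation}\label{form}
P(s)=\nabla^\dagger\nabla s+Q(x,s,\nabla s),
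\end{equation}
where $Q$ is a smooth fiber preserving map. Two properties will be needed.
\begin{itemize}
\item[(P1)] For each smooth local section $s$ and each $\delta>0$, the function $\rho=(|s|^2+\delta^2)^{1/2}$ satisfies
$$
\rho\,\Delta\rho\leq(P(s)-P(0),s).
$$
\item[(P2)] For each $C$ there is a $C'$ such that every smooth section with $|s|\leq C$ and $|P(s)|\leq C$ on $M$ satisfies $|\nabla s|\leq C'$.
\end{itemize}

\begin{Definition}
Let $\lambda,\varepsilon>0$. A \emph{$(\lambda,\varepsilon)$-solution} for $P$ is a compactly supported section $s$, of class $\W^{2,q}$ for all $q<\infty$ and smooth on $\Omega:=\{s\neq0\}$, such that
$$
P(s)=-(\lambda+\varepsilon|s|)\frac{s}{|s|}\ \text{ on }\Omega,\qquad |P(0)|\leq\lambda\ \text{ a.e. on }M\setminus\Omega .
$$
\end{Definition}

\begin{Proposition}\label{exist}
If $M$ is closed and $P$ satisfies \emph{(P1)} and \emph{(P2)}, then for all $\lambda,\varepsilon>0$ there is a $(\lambda,\varepsilon)$-solution with $\varepsilon|s|\leq\|P(0)\|_\infty$.
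\end{Proposition}

\begin{proof}
Fix $\delta>0$ and consider, for $t\in[0,1]$,
\begin{equation}\label{homotopy}
P(s)+\lambda s/\rho+\varepsilon s=(1-t)P(0).
\end{equation}
This is the fixed point equation of
$$
\mathcal F_t(s):=(\nabla^\dagger\nabla+1)^{-1}\big(s-Q(\bullet,s,\nabla s)-\lambda s/\rho-\varepsilon s+(1-t)P(0)\big).
$$
The $\mathcal F_t$ form a compact homotopy of continuously differentiable maps on the space of $\C^1$-sections, and their fixed points are smooth by elliptic regularity.

Let $s$ solve (\ref{homotopy}). At a maximum point of $\rho$, (P1) gives
$$
0\leq(P(s)-P(0),s)\leq t|P(0)||s|-\varepsilon|s|^2 .
$$
Hence $\varepsilon|s|\leq t\|P(0)\|_\infty$ on $M$. Now (\ref{homotopy}) bounds $P(s)$, and (P2) bounds $s$ in $\C^1$, uniformly in $t$ and $\delta$.

For $t=0$ the only solution is $s=0$, and we claim that it is nondegenerate. Let $L$ be the linearization of $P$ at $0$. Apply (P1) to $(\sigma s,\sigma\delta)$, divide by $\sigma^2$ and let $\sigma\to0+$. This gives $\rho\Delta\rho\leq(Ls,s)$. Evaluating at a maximum point of $\rho$, we see that $Ls+(\lambda/\delta+\varepsilon)s=0$ forces $s=0$. So the Leray-Schauder degree of $\mathrm{id}-\mathcal F_t$ on a large ball is $\pm1$, and (\ref{homotopy}) has a solution $s_\delta$ for $t=1$.

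By the $\C^1$-bound and (\ref{form}), the $s_\delta$ are bounded in every $\W^{2,q}$. Along a sequence $\delta\to0$ they converge to some $s$, in $\C^1$ and weakly in every $\W^{2,q}$. We may assume that $s_\delta(|s_\delta|^2+\delta^2)^{-1/2}$ converges weakly to a section $z$. Then $|z|\leq1$, $z=s/|s|$ on $\Omega$, and $P(s)+\lambda z+\varepsilon s=0$ a.e. In particular $s$ is smooth on $\Omega$. Finally, (\ref{local}) gives $P(0)=P(s)=-\lambda z$ a.e. on $M\setminus\Omega$.
\end{proof}

The bounds in this proof depend on all the data. They will not enter the final constants, which come from the first inequality of the next lemma.

\begin{Lemma}\label{mass}
If $P$ satisfies \emph{(P1)}, then every $(\lambda,\varepsilon)$-solution satisfies
$$
\int_\Omega(\lambda+\varepsilon|s|)\,\Id\mu\leq\int_\Omega|P(0)|\,\Id\mu,\qquad
\int\big|\Id|s|\big|^2\Id\mu\leq\int|P(0)||s|\,\Id\mu .
$$
\end{Lemma}

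\begin{proof}
The function $\rho-\delta$ is compactly supported and lies in every $\W^{2,q}$. By (P1) on $\Omega$ and (\ref{local}) on its complement,
\begin{equation}\label{kato}
\Delta\rho\leq\big(|P(0)|-\lambda-\varepsilon|s|\big)|s|/\rho\qquad\text{a.e. on }M.
\end{equation}
Integrating and letting $\delta\to0$ gives the first claim. For the second, multiply $\Delta\rho\leq|P(0)|$ by $\rho-\delta\in[0,|s|]$, integrate by parts and let $\delta\to0$.
\end{proof}

The following lemma turns estimates at single levels into $\IL^p$-bounds. It concerns two fixed functions, so no linearity is involved.

\begin{Lemma}\label{extra}
Let $\ell\geq3$ be an integer and $\theta=1-1/\ell$. Let $a,b\geq0$ be bounded measurable functions on a $\sigma$-finite measure space $(Y,\nu)$ which vanish outside a set of finite measure. Let $T\geq0$, and assume $T=0$ or $\nu(Y)=1$. Suppose that for all $\lambda,\eta>0$ there is a set $\Omega$ of finite measure such that $a\leq\lambda$ a.e. on $Y\setminus\Omega$ and
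\begin{equation}\label{hyp}
\int_{Y\setminus\Omega}(b^2-a^2)\,\Id\nu+\int_\Omega(\lambda^2-2\lambda a)\,\Id\nu\leq T/\theta+\eta .
\end{equation}
Then $G:=(\theta b^2+(1-\theta)a^2)^{1/2}$ satisfies, for $1<p\leq2$ and $\lambda>0$,
$$
\|G\|_p\leq A(\ell,p)\|a\|_p+2\sqrt T,\qquad \lambda\,\nu\{G>\lambda\}\leq2\|a\|_1+2\sqrt T .
$$
\end{Lemma}

\begin{proof}
Outside $\Omega$, the inequality $G>\lambda$ implies $b>\lambda$. So (\ref{hyp}) gives
$$
\lambda^2\nu\{G>\lambda\}\leq\lambda^2\nu(\Omega)+\int_{Y\setminus\Omega}b^2\,\Id\nu\leq2\lambda\|a\|_1+T/\theta+\eta .
$$
This proves the second claim for $\lambda^2\geq T/\theta$. For smaller $\lambda$ it follows from $\nu(Y)=1$.

For the first claim we may assume $p<2$, by continuity. Define
$$
U_\lambda:=\begin{cases}b^2-a^2&\text{where }a+b\leq\lambda,\\ \lambda^2-2\lambda a&\text{where }a+b>\lambda.\end{cases}
$$
The two expressions differ by $b^2-(\lambda-a)^2$. Hence $U_\lambda\leq\lambda^2-2\lambda a$ everywhere, and $U_\lambda\leq b^2-a^2$ wherever $a\leq\lambda$. By (\ref{hyp}), and since $T=0$ or $\nu(Y)=1$,
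\begin{equation}\label{onelevel}
\int_YU_\lambda\,\Id\nu\leq\min(\lambda^2,T/\theta).
\end{equation}
With $c_p=2/(p(2-p))$, direct integration gives
\begin{align*}
\int_0^\infty U_\lambda\,\lambda^{p-3}\Id\lambda&=c_p\Big(b-\frac a{p-1}\Big)(a+b)^{p-1},\\
\int_0^\infty\min(\lambda^2,T/\theta)\,\lambda^{p-3}\Id\lambda&=c_p\,(T/\theta)^{p/2}.
\end{align*}
Fubini's theorem applies, because $\int_0^\infty|U_\lambda|\lambda^{p-3}\Id\lambda\leq C(p)(a+b)^p$. Therefore
$$
\int_Y\Big(b-\frac a{p-1}\Big)(a+b)^{p-1}\Id\nu\leq(T/\theta)^{p/2}.
$$
Lemma \ref{elem} now yields
$$
\|G\|_p^p-A(\ell,p)^p\|a\|_p^p\leq2\theta\,(T/\theta)^{p/2}\leq(2\sqrt T)^p ,
$$
and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{maps}}\label{secmaps}

Fix $\kappa>K$, and let $\theta=1-1/\max(m,3)$. The function $\psi=\Id(\bullet,o)^2/2$ is smooth on $N$, and $\Hess(\psi)$ dominates the metric of $N$. For $v:M\to N$ put
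$$
\mathcal T(v):=-\tau(v)+\kappa\,\grad(\psi)\circ v ,
$$
and define $a_v,b_v\geq0$ by
$$
a_v:=|\mathcal T(v)|,\qquad\theta b_v^2:=|\Hess(v)|^2-(1-\theta)|\tau(v)|^2 .
$$

\emph{Step 1: the $\IL^2$-estimate.} Let $v$ be smooth and equal to $o$ outside a compact set. The integrated Eells-Sampson formula \cite{ES} gives
$$
\|\Hess(v)\|_2^2\leq\|\tau(v)\|_2^2+K\|\Id v\|_2^2.
$$
Integrating (\ref{chain}) with $\varphi=\psi$ gives $-\int(\tau(v),\grad(\psi)\circ v)\Id\mu\geq\|\Id v\|_2^2$. Since $K/\theta\leq2\kappa$, we obtain
\begin{equation}\label{L2}
\|b_v\|_2^2\leq\|\tau(v)\|_2^2+2\kappa\|\Id v\|_2^2\leq\|a_v\|_2^2 .
\end{equation}
By approximation in the global chart $\exp_o^{-1}$, this extends to such maps of class $\W^{2,q}$, $q>m$.

\emph{Step 2: the operator.} For a section $s$ of $V=u^*\mathrm TN$ let $\gamma(t)=\exp_u(ts)$ and $v=\gamma(1)$. Then
$$
P(s):=\big((\Id\exp_u)_s\big)^{-1}\mathcal T(v)-\kappa s
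$$
has the form (\ref{form}), and $|P(0)|=a_u$. The function $(\Id(\bullet,\bullet)^2+\delta^2)^{1/2}$ is smooth and convex on $N\times N$. As in \cite{SY}, we apply (\ref{chain}) to this function and the map $(u,v)$, and find
$$
\rho\Delta\rho\leq-(\tau(v),\gamma'(1))+(\tau(u),\gamma'(0)).
$$
Moreover $(\psi\circ\gamma)'(1)-(\psi\circ\gamma)'(0)\geq|s|^2$. By the Gauss lemma,
$$
\rho\Delta\rho\leq(\mathcal T(v),\gamma'(1))-(\mathcal T(u),\gamma'(0))-\kappa|s|^2=(P(s)-P(0),s).
$$
This is (P1).

If the domain is closed, (P2) holds too. Otherwise there are maps $v_j$ with values in a fixed compact set, with uniformly bounded tension fields, and with $L_j:=\max|\Id v_j|\to\infty$. Dilate the domain by $L_j$ around a maximum point. The rescaled maps have differentials bounded by $1$ and tension fields tending to $0$. By interior $\W^{2,q}$-estimates, a subsequence converges in $\C^1_{\mathrm{loc}}$ to a harmonic map $\IR^m\to N$ with bounded image and nonzero differential at the origin. But such a map is constant by Cheng's Liouville theorem \cite{Ch}. Note that this step uses no curvature condition on the domain.

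\emph{Step 3: for every $\lambda>0$ there is a $(\lambda,\kappa)$-solution on $M$.} For closed $M$ this is Proposition \ref{exist}. Otherwise, let $Z\neq\emptyset$ be a compact set outside of which $u=o$. For any $x\in M$ and $r=\Id(x,\bullet)$, Laplacian comparison gives $-\Delta\sqrt{1+r^2}\leq C(m,K)$ in the barrier sense. Choose $c,R>0$ with
$$
c\,C(m,K)<\lambda,\qquad c\big(\sqrt{1+R^2}-1\big)>\|a_u\|_\infty/\kappa .
$$
By doubling a large smooth domain \cite[Appendix B]{GP}, we find a closed manifold $M'$ that contains the $5R$-neighborhood of $Z$ as an open Riemannian submanifold. Extend $u$ by $o$, and let $s$ be the $(\lambda,\kappa)$-solution on $M'$ from Proposition \ref{exist}. Then $|s|\leq\|a_u\|_\infty/\kappa$, and (\ref{kato}) gives $\Delta|s|\leq-\lambda$ on $\Omega\setminus Z$.

We claim that $s(x)=0$ whenever $R<\Id(x,Z)<3R$. If not, the function $|s|-c(\sqrt{1+r^2}-1)$ has a positive maximum in the open ball $\mathrm B_R(x)$. The maximum point lies in $\Omega\setminus Z$, and there
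$$
\lambda\leq-\Delta|s|\leq c\,C(m,K),
$$
a contradiction. So we may restrict $s$ to the $2R$-neighborhood of $Z$ and extend it by zero to $M$. This is the required solution.

\emph{Step 4: conclusion.} Let $v=\exp_u(s)$ for this solution. On $\Omega$ we have $P(s)+\kappa s=-\lambda s/|s|$, so $a_v=\lambda$ there. By (\ref{local}), $a_v=a_u$ and $b_v=b_u$ a.e. outside $\Omega$. Thus (\ref{L2}) and Lemma \ref{mass} give
$$
\int_{M\setminus\Omega}(b_u^2-a_u^2)\,\Id\mu\leq\lambda^2\mu(\Omega)\leq\int_\Omega(2\lambda a_u-\lambda^2)\,\Id\mu .
$$
Hence Lemma \ref{extra} applies to $a_u,b_u$ with $T=0$. The functions $a_u$ and $|\tau(u)|$ differ by at most $\kappa\,\Id(u,o)$, and so do $G$ and $|\Hess(u)|$. Consequently
$$
\|\Hess(u)\|_p\leq A(m,p)\|\tau(u)\|_p+(A(m,p)+1)\,\kappa\,\|\Id(u,o)\|_p .
$$
Letting $\kappa\searrow K$ proves (\ref{czmaps}). If $K=0$, then $G\to|\Hess(u)|$ pointwise and $a_u\to|\tau(u)|$ in $\IL^1$ as $\kappa\to0$. The weak type bound then follows from Lemma \ref{extra} and Fatou's lemma. \qed

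\section{Calder\'on-Zygmund inequalities on K\"ahler manifolds}\label{seckaehler}

Fix $(E,h)\to X$, and let $\partial_h$ be the $(1,0)$-part of the Chern connection. Let $V$ be the bundle of $h$-self-adjoint endomorphisms, with $(s,t)=\tr(st)$. A section $s$ of $V$ defines the metric $h_s=h(\mathrm e^s\bullet,\bullet)$, and
\begin{equation}\label{change}
\Phi_{h_s}=\Phi_h+i\Lambda\bar\partial\big(\Psi_s\partial_hs\big),\qquad\Psi_st:=\int_0^1\mathrm e^{-rs}\,t\,\mathrm e^{rs}\,\Id r .
\end{equation}
In a unitary eigenbasis of $s$, the map $\Psi_s$ multiplies each matrix entry by a positive number, which is $1$ on the diagonal. In particular
\begin{equation}\label{gauss}
\Psi_ss=s,\qquad\tr(s\,\Psi_st)=\tr(st).
\end{equation}
Since $\Psi_s=\mathrm e^{-s}(\Id\exp)_s$, it maps $V$ bijectively onto the $h_s$-self-adjoint endomorphisms. So
$$
P(s):=2\Psi_s^{-1}\Phi_{h_s}
$$
is a section of $V$. By (\ref{change}), $P$ has the form (\ref{form}), and $P(0)=2\Phi_h$. The next lemma adapts estimates from \cite{UY} and \cite{BS}.

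\begin{Lemma}\label{adm}
This operator satisfies \emph{(P1)} and \emph{(P2)}.
\end{Lemma}

\begin{proof}
By (\ref{gauss}), $\rho\,\partial\rho=\tr(s\,\Psi_s\partial_hs)$. We apply $i\Lambda\bar\partial$ to this identity. In unitary coordinates at a point write $\partial_hs=\sum s_j\Id z^j$, so that $\bar\partial s=\sum s_j^*\Id\bar z^j$. Then
$$
\tfrac12\rho\Delta\rho-\sum_j|\partial_j\rho|^2=\tr\big(s(\Phi_{h_s}-\Phi_h)\big)-\sum_j\tr(s_j^*\,\Psi_ss_j).
$$
The first term on the right equals $\frac12(P(s)-P(0),s)$. In a unitary eigenbasis of $s$,
$$
|\partial_j\rho|^2=\rho^{-2}|\tr(s\,s_j)|^2\leq\sum_\alpha|(s_j)_{\alpha\alpha}|^2\leq\tr(s_j^*\,\Psi_ss_j).
$$
This proves (P1).

Suppose that (P2) fails along a sequence of sections. In local holomorphic frames the corresponding metrics are positive matrices $H$ for which $H$, $H^{-1}$ and $\Lambda\bar\partial(H^{-1}\partial H)$ are uniformly bounded. Rescale around maximum points of $|\nabla s|$ as in Step 2 of Section \ref{secmaps}. In the limit we get a smooth nonconstant positive matrix function $H$ on $\mathbb C^n$, with $H$ and $H^{-1}$ bounded, such that $\sum\partial_{\bar j}(H^{-1}H_j)=0$, where $H_j=\partial_jH$. This equation gives
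$$
\sum\partial_j\partial_{\bar j}H=\sum H_j^*H^{-1}H_j,\qquad
\sum\partial_j\partial_{\bar j}H^{-1}=\sum H^{-1}H_jH^{-1}H_j^*H^{-1}.
$$
Both right-hand sides are nonnegative matrices. So the averages of $H$ over balls of radius $R$ increase to a matrix $H_\infty$ as $R\to\infty$. As $H$ is bounded, $H_\infty$ does not depend on the center, and $H\leq H_\infty$ everywhere.

Let $\sigma(R)$ be the mean of $\tr H$ over $\partial\mathrm B_R(0)$. It is bounded and increasing, and the divergence theorem gives
$$
R^{2-2n}\int_{\mathrm B_R(0)}|\Id H|^2\leq C\big(\sigma(2R)-\sigma(R)\big)\longrightarrow0 .
$$
By the Poincar\'e inequality, the average of $|H-H_\infty|^2$ over $\mathrm B_R(0)$ tends to $0$. Thus the averages of $H^{-1}$ increase to $H_\infty^{-1}$, which gives $H^{-1}\leq H_\infty^{-1}$. Hence $H\equiv H_\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bundles}]
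Let $\theta=1-1/\max(n,3)$, and define $a_s,b_s\geq0$ by
$$
a_s:=|\Phi_{h_s}|,\qquad\theta b_s^2:=|F_{h_s}|^2-(1-\theta)a_s^2 ,
$$
with norms taken with respect to $h_s$. Then (\ref{CW}) reads
\begin{equation}\label{CW2}
\int_X(b_s^2-a_s^2)\,\Id\nu=T(E)/\theta .
\end{equation}
It suffices to verify the hypothesis of Lemma \ref{extra} for $a=a_0$, $b=b_0$ and $T=T_+(E)$, since then $G=|F_h|$.

If $\lambda\leq2\|a\|_1$, take $\Omega=X$. Let now $\lambda>2\|a\|_1$. For $\varepsilon>0$, Proposition \ref{exist} and Lemma \ref{adm} provide a $(2\lambda,2\varepsilon)$-solution $s$. Almost everywhere outside $\Omega=\{s\neq0\}$ we have $a\leq\lambda$, and also $a_s=a$, $b_s=b$ by (\ref{local}). On $\Omega$, (\ref{gauss}) gives $\Phi_{h_s}=-(\lambda+\varepsilon|s|)s/|s|$. The norms of $s$ with respect to $h$ and $h_s$ agree, so $a_s=\lambda+\varepsilon|s|$ there. By (\ref{CW2}) and Lemma \ref{mass},
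\begin{align*}
\int_{X\setminus\Omega}(b^2-a^2)\,\Id\nu&\leq T/\theta+\int_\Omega(\lambda+\varepsilon|s|)^2\,\Id\nu,\\
\int_\Omega(\lambda^2-2\lambda a)\,\Id\nu&\leq-\int_\Omega(\lambda^2+2\lambda\varepsilon|s|)\,\Id\nu .
\end{align*}
The sum of these inequalities is (\ref{hyp}) with $\eta=\varepsilon^2\|s\|_2^2$.

It remains to bound $\|s\|_2$ independently of $\varepsilon$. By Lemma \ref{mass}, $\nu(\Omega)\leq\|a\|_1/\lambda\leq1/2$. So $|s|$ vanishes on at least half of $X$. The Poincar\'e inequality and the second part of Lemma \ref{mass} give
$$
\|s\|_2^2\leq C(X,\omega)\big\|\Id|s|\big\|_2^2\leq2C(X,\omega)\|a\|_2\|s\|_2 .
$$
Thus $\eta\to0$ as $\varepsilon\to0$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Give $E=\mathrm T^{1,0}X$ the K\"ahler metric $h$. Then $|F_h|=|\Rm|$, and the K\"ahler symmetries give $|\Phi_h|=|\Ric|$. Theorem \ref{bundles} yields (\ref{curvweak}) and the first inequality in (\ref{curv}). The induced metric on $\det E$ has curvature of norm $|\Ric|$ and mean curvature $S$. Applied to this line bundle, Theorem \ref{bundles} gives
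$$
\|\Ric\|_p\leq\frac{\|S\|_p}{p-1}+2\Theta,
$$
and the second inequality in (\ref{curv}) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lower}]
The endomorphism $\Ric+K$ is nonnegative, so its norm is at most its trace $S+nK$. Hence $\|\Ric\|_1\leq\overline S+2nK$, and (\ref{curvweak}) applies. In the Fano case $\overline S=n$. Moreover $\Theta$ takes finitely many values, because Fano manifolds of dimension $n$ form finitely many deformation families \cite{KMM}.
\end{proof}

\section{Optimality of the constants and of the exponents}\label{secopt}

\begin{Proposition}\label{best}
Let $1<p\leq2$.\\
\emph{a)} If a Riemannian manifold of dimension $m\geq3$ satisfies $\mathrm{CZ}(p)$, then $C_2\geq A(m,p)$.\\
\emph{b)} If $n\geq3$, the constant $A(n,p)$ in Theorem \ref{bundles} cannot be lowered on any $X$, even for the trivial line bundle.
\end{Proposition}

\begin{proof}
a) Apply $\mathrm{CZ}(p)$ to $\varphi(\bullet/t)$ in normal coordinates and let $t\to0$. This gives $\|\Hess(\varphi)\|_p\leq C_2\|\Delta\varphi\|_p$ for all $\varphi\in\C^\infty_{\mathrm c}(\IR^m)$. Fix $0\neq\chi\in\C^\infty_{\mathrm c}(\IR)$, and let $\varphi$ be the compactly supported radial function with
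$$
\varphi'(r)=r^{1-m/p}\chi(L^{-1}\log r).
$$
Its Hessian has the eigenvalue $r^{-m/p}\chi$ with multiplicity $m-1$, and the radial eigenvalue $r^{-m/p}((1-m/p)\chi+\chi'/L)$. Substituting $L^{-1}\log r$ in the integrals and letting $L\to\infty$, we get
$$
C_2^2\geq\frac{m-1+(1-m/p)^2}{(m-m/p)^2}=A(m,p)^2 .
$$

b) For $h=\mathrm e^{-u}$ one has $F_h=\partial\bar\partial u$ and $T(E)=0$. Scaling reduces the claim to $\mathbb C^n$. Take $u=\varphi(|z|^2)$ compactly supported with $\varphi'(t)=t^{-n/p}\chi(L^{-1}\log t)$. The complex Hessian has the eigenvalues $\varphi'$, with multiplicity $n-1$, and $(t\varphi')'$. So the computation in a) applies with $n$ in place of $m$.
\end{proof}

\begin{Proposition}\label{range}
Let $n\geq2$, and let $p=1$ or $p>2$. There is no constant $C$ such that $\|\Rm\|_p\leq C(\|\Ric\|_p+\Theta)$ on all compact K\"ahler $n$-manifolds.
\end{Proposition}

\begin{proof}
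Let $p=1$. On a flat torus $\Theta=0$. Apply the inequality to $\omega+t\,i\partial\bar\partial\varphi$, divide by $t$ and let $t\to0+$. This gives
$$
\|\varphi_{1\bar11\bar1}\|_1\leq C\sum_{j,k}\|\Delta\varphi_{j\bar k}\|_1,
$$
first on the torus and then, by scaling, for all $\varphi\in\C^\infty_{\mathrm c}(\mathbb C^n)$. By Ornstein's theorem \cite{Or}, such an $\IL^1$-inequality between homogeneous constant coefficient operators of equal order forces the operator on the left to be a linear combination of those on the right. This is impossible, as $|\xi|^2$ does not divide $|\xi_1|^4$.

Let $p>2$. The Kummer construction \cite{Do} gives Ricci-flat K\"ahler metrics on a K3 surface which converge, smoothly away from the exceptional curves and with converging volumes, to a flat orbifold. Along this sequence $|\Rm|\to0$ in measure, while $\|\Rm\|_2=\Theta$ tends to a positive number by (\ref{CW}). Hence $\|\Rm\|_p\to\infty$. For $n>2$, take products with a fixed flat torus.
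\end{proof}

Finally, the exponent $1$ in Corollary \ref{lower} cannot be raised. Indeed, smoothing a conical metric of positive curvature on $\mathbb{CP}^1$ concentrates a fixed amount of curvature near a point, and one can take products with $\mathbb{CP}^{n-1}$.

\appendix

\section{An elementary inequality}

The limiting case $\theta=1$ of the following lemma is due to Burkholder.

\begin{Lemma}\label{elem}
Let $\ell\geq3$ be an integer, $\theta=1-1/\ell$, $1<p<2$ and $k=1/(p-1)$. There is an $\alpha\in(0,2\theta]$ such that for all $a,b\geq0$,
$$
\big(\theta b^2+(1-\theta)a^2\big)^{p/2}-A(\ell,p)^pa^p\leq\alpha\,(b-ka)(a+b)^{p-1}.
$$
\end{Lemma}

\begin{proof}
By homogeneity and continuity we may take $a=1$. Put $q=2-p=1-1/k$ and
$$
\phi(b):=(1+b)(\theta b^2+1-\theta)^{-1/2},\qquad\alpha:=\theta\,\phi(k)^q .
$$
The function $\phi$ increases up to $b=1/(\ell-1)$ and then decreases. Since $k>1$, we have $\phi(k)<\phi(1)=2$, so $\alpha\leq2\theta$. Let $D(b)$ be the right-hand side minus the left-hand side. Then $D(k)=0$ and
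$$
D'(b)=p\,\theta\,b\,(1+b)^{-q}\big(\phi(k)^q-\phi(b)^q\big).
$$
Thus $D$ increases on $[k,\infty)$. If $\phi(0)=\sqrt\ell\geq\phi(k)$, then $D$ decreases on $[0,k]$ and we are done. This covers $\ell\geq4$, and also $\ell=3$ with $k\geq2$.

Let $\ell=3$ and $1<k<2$. On $[0,k]$ the function $D$ first increases and then decreases, so it suffices to show $D(0)\geq0$. With $z=(2k^2+1)^{1/2}$ this is equivalent to
$$
(z^q-1)+2k\big((1+k)^q-1\big)\leq2k^2q .
$$
For $t\geq1$ one has $t^q-1\leq q(t-1)t^{(q-1)/2}$, because $\sinh(qx)\leq q\sinh x$ for $x\geq0$. As $2k^2=z^2-1$, it is therefore enough to prove
\begin{equation}\label{last}
\frac{z^{-1/(2k)}}{1+z}+(1+k)^{-1/(2k)}\leq1 .
\end{equation}

The function $3^k-2k^2-1$ vanishes at $0,1,2$ and has positive third derivative, so it is negative on $(1,2)$. This gives $z^{-1/(2k)}\leq3^{-1/4}$. Next, $z\geq(2k+1)/\sqrt3$ by the Cauchy-Schwarz inequality. Finally, the convex function $k^{-1}\log(1+k)$ lies above its tangent at $1$, hence above $\log2-(k-1)/5$. So the left-hand side of (\ref{last}) is at most
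$$
\frac{3^{-1/4}}{1+(2k+1)/\sqrt3}+\frac{\mathrm e^{(k-1)/10}}{\sqrt2}.
$$
This expression is convex in $k$ and is less than $0.99$ at $k=1$ and at $k=2$. This proves (\ref{last}).
\end{proof}

\end{document}
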